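# Potential automorphy for $GL_n$ beyond the ordinary case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Qian proved that regular ordinary $p$-adic Galois representations of a CM field, with large residual image, are potentially automorphic. We prove the same for all regular Fontaine–Laffaille representations, with no ordinarity or self-duality hypothesis. It follows that every irreducible regular compatible system over a CM field is potentially automorphic. It also follows that the Galois representations attached to any regular algebraic cuspidal representation of $GL_n$ over a CM field are irreducible for a density one set of primes. The main tool is an automorphy lifting theorem that changes the weight on non-ordinary components.

## 1. Introduction

A *CM field* is an imaginary CM or totally real field. Let $p$ be an odd prime and fix $\iota:\overline{\mathbb Q}_p\cong\mathbb C$. A representation of $G_F$ is *automorphic* if it is the representation $r_\iota(\pi)$ attached in [HLTT] to a regular algebraic cuspidal representation $\pi$ of $GL_n(\mathbb A_F)$.

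### Previous results

Qian [Q, Theorem 1.4] proved potential automorphy for regular *ordinary* $r$ such that $\bar r$ is decomposed generic, has enormous image on $G_{F(\zeta_p)}$, and takes a scalar value outside $G_{F(\zeta_p)}$. The image hypothesis has since been weakened, through the work of Miagkov–Thorne [MT] and Matsumoto [Ma].

To our knowledge, the general results without ordinarity cover three classes:

* polarizable potentially diagonalizable representations, and regular polarizable compatible systems [BLGGT, PT];
* symmetric powers of rank two compatible systems [ACC+, BCGNT, Ma];
* many potentially diagonalizable representations that are essentially self-dual, or whose Hodge–Tate weights are at least $n$ apart [Ma].

They do not cover, for example, a general rank three system with Hodge–Tate weights $\{0,1,3\}$ at some embedding.

Irreducibility of $r_\iota(\pi)$ for a density one set of primes was known for polarizable $\pi$ under restrictions on the weight or on $n$ (see [BLGGT, FW]), and in some cases of small rank (see [BH, GL4]).

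### New results

We say that $\bar r:G_F\to GL_n(\overline{\mathbb F}_p)$ satisfies **(G)** if the following hold.

* **(G1)** $\bar r|_{G_{F(\zeta_p)}}$ is irreducible.
* **(G2)** $\bar r$ is decomposed generic. That is, some prime $l\ne p$ splits completely in $F$, and at each $v\mid l$ the representation $\bar r$ is unramified with Frobenius eigenvalues satisfying $x_i/x_j\neq l$ for $i\ne j$.
* **(G3)** For some $g\in G_F$, the value $\bar\epsilon(g)$ of the cyclotomic character is not an eigenvalue of $\operatorname{ad}\bar r(g)$.

Qian's residual hypotheses imply (G).

**Theorem A.** *Let $F$ be a CM field and $p>4n+1$. Let $r:G_F\to GL_n(\overline{\mathbb Z}_p)$ be continuous and unramified almost everywhere, with $\bar r$ satisfying (G). Suppose that for each $v\mid p$:*

1. *$r|_{G_{F_v}}$ is de Rham, and for each $\tau$ its $\tau$-Hodge–Tate weights are distinct and differ by at most $p-2$;*
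2. *either $F_v/\mathbb Q_p$ is unramified and $r|_{G_{F_v}}$ is crystalline, or $r|_{G_{F_v}}$ is potentially crystalline and ordinary, or, more generally, $r|_{G_{F_v}}$ is potentially asymptotically ordinary (Definition 2.1).*

*Then, for any number field $F^{\rm av}$, there is a CM field $E$, Galois over $\mathbb Q$ and linearly disjoint from $F^{\rm av}$, such that $r|_{G_{FE}}$ is automorphic. One $E$ can be chosen for any finite collection of such $r$.*

**Theorem B.** *Let $\mathcal R=\{r_\lambda\}$ be a regular weakly compatible system over a CM field $F$, in the sense of [BLGGT, §5.1]. For all $\lambda$ above a density one set of primes, there is a finite Galois CM extension of $F$ over which all irreducible constituents of $r_\lambda$ are irreducible and automorphic. In particular, $L^S(\mathcal R,s)$ has meromorphic continuation to $\mathbb C$, and $\mathcal R$ is potentially automorphic if it is irreducible.*

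**Theorem C.** *Let $F$ be a CM field and let $\pi$ be a regular algebraic cuspidal representation of $GL_n(\mathbb A_F)$. For a density one set of primes $p$, and every $\iota$, the representation $r_\iota(\pi)$ is irreducible.*

Theorem A removes ordinarity from Qian's theorem throughout the Fontaine–Laffaille range. It does not recover his theorem for small $p$, large weights, or nonzero monodromy at $p$.

### Method

On the non-ordinary part of cohomology, $U_p$ is nilpotent modulo $p$. After Taylor–Wiles patching it need not be. Once it is inverted, patched mod $p$ cohomology is independent of the weight, by Hida's argument. This transfers automorphy between components of local lifting rings of different weights, provided they share what we call a *branch* (§3). We show in §4 that any two totally non-ordinary branches coincide after a finite extension. Harris's tensor product trick [Ha] reduces Theorem A to that case.

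We borrow several other ideas. Hecke operators are treated as functions on the Emerton–Gee stack in [Lee]. Connecting lattices by rational curves goes back to Kisin [K2]. Step 1 of §4 is a cyclotomic version of the canonical actions of Caruso–Liu (see [EG, §4.5]). The Euler characteristic argument in §5 extends the form of Taylor's Ihara avoidance given in [ACC+, §6.3]. Hevesi's local–global compatibility theorem [He] is an essential input, and Theorem C also uses [AHTW].

### Conventions

The character $\epsilon$ has Hodge–Tate weight $-1$. Uniformizers correspond to geometric Frobenius, which the unramified character $\operatorname{ur}(\alpha)$ sends to $\alpha$.

The coefficient ring $\mathcal O$ has uniformizer $\varpi$ and finite residue field $\mathbb F$. We enlarge it freely, in particular to make the finitely many components under discussion geometrically irreducible.

We use solvable base change and descent in the form [ACC+, Proposition 6.5.13]. Suppose $L/\mathbb Q$ is Galois and contains $\zeta_p$ and the field cut out by $\bar r$. By Chebotarev's theorem, (G) persists over $FE$ whenever $E/\mathbb Q$ is Galois and linearly disjoint from $L$.

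## 2. Asymptotically ordinary representations

Let $K/\mathbb Q_p$ be finite, with uniformizer $\varpi_K$ and residue field of order $q=p^f$. A *weight* is a tuple of integers $h=(h_{\tau,1}<\dots<h_{\tau,n})_{\tau:K\to\overline{\mathbb Q}_p}$.

Let $\rho:G_K\to GL_n(\overline{\mathbb Z}_p)$ be semistable with Hodge–Tate weights $h$. A *refinement* is an ordering $\varphi_1,\dots,\varphi_n$ of the eigenvalues of $\varphi^f$ on $D_{\rm st}(\rho)$. Put

$$\alpha_i=\varphi_i\prod_\tau\tau(\varpi_K)^{-h_{\tau,i}},\qquad U_i=\alpha_1\cdots\alpha_i,\qquad U_0=1. \tag{2.1}$$

Weak admissibility gives $|U_i|\le1$ and $|U_n|=1$. If all the $U_i$ are units, the first $i$ eigenspaces span a weakly admissible subobject. Then $\rho$ is upper triangular, with diagonal characters $\chi_i$ given by

$$\chi_i(\operatorname{Art}\varpi_K)=\alpha_i,\qquad \chi_i(\operatorname{Art}x)=\prod_\tau\tau(x)^{-h_{\tau,i}}\quad(x\in\mathcal O_K^\times). \tag{2.2}$$

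For crystalline $\rho,\rho'$, write $\rho\sim\rho'$ if, up to conjugation, they lie on one geometric component of a crystalline lifting ring. This is an equivalence relation, compatible with restriction, sums and tensor products [BLGGT, §1.4].

Call a sequence $(x_k)$ in $\overline{\mathbb Q}_p$ *Gaussian* if $|x_k-c|\to1$ for every $c\in\overline{\mathbb Z}_p$. Equivalently, $|P(x_k)|\to1$ for every $P\in\overline{\mathbb Z}_p[x]$ with $\bar P\ne0$. We use two immediate facts.

* If $|x_k|\to1$ and $|x_k|\ne1$ for all $k$, then $(x_k)$ is Gaussian.
* If $(x_k)$ is Gaussian and $\bar P/\bar Q$ is a nonconstant rational function, then $(P(x_k)/Q(x_k))$ is Gaussian.

**Definition 2.1.** A crystalline $\rho$ of weight $h$ is *asymptotically ordinary* (a.o.) if there are refined representations $\rho_k\sim\rho$ such that $|\alpha_i(\rho_k)|\to1$ for all $i$, and $(\alpha_i(\rho_k)/\alpha_j(\rho_k))_k$ is Gaussian for all $i\ne j$. It is *strictly* a.o. if one can also arrange that $|U_i(\rho_k)|<1$ for $0<i<n$. "Potentially" means after restriction to a finite extension of $K$.

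Changing $\varpi_K$, twisting by a crystalline character, or restricting to a finite extension replaces $\alpha_i$ by $c_i\alpha_i^m$, for fixed units $c_i$ and a fixed $m\geq1$. So these operations preserve both properties.

**Lemma 2.2.** *Let $\rho$ be crystalline of weight $h$.*

1. *If $\rho$ is ordinary, it is potentially a.o.*
2. *If $K/\mathbb Q_p$ is unramified and $h_{\tau,n}-h_{\tau,1}\le p-2$ for all $\tau$, then $\rho$ is a.o.*

*Proof.* Choose $y_k$ with $|y_k|<1$ and $|y_k|\to1$.

(1) After restriction, $\bar\rho$ is trivial, and then $\rho\sim\bigoplus\chi_i$ by [BLGGT, §1.4]. Twist the $\chi_i$ by residually trivial unramified characters so that $\alpha_i=1+y_k^i$.

(2) After twisting, the weights lie in $[0,p-2]$. Take $\varpi_K=p$. In bases adapted to the filtration, the $f$ partial Frobenius maps of the Fontaine–Laffaille module have matrices
$$A_j\operatorname{diag}(p^{h_{j,1}},\dots,p^{h_{j,n}}),\qquad A_j\in GL_n(\overline{\mathbb Z}_p).$$
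By interpolation, choose $A_j(y)\in M_n(\overline{\mathbb Z}_p[y])$ such that:

* $A_j(0)=A_j$ and $A_j(1)=1$ for all $j$;
* $A_j(-1)=1$ for $j>1$;
* $A_1(-1)$ is diagonal, with residually distinct unit entries.

The matrices $A_j(y_k)$ define a lift $\rho_k$ of $\bar\rho$. The Fontaine–Laffaille lifting ring is formally smooth [CHT, §2.4.1], so $\rho_k\sim\rho$.

Let $m_i(y)$ be the product over $j$ of the leading $i\times i$ minors of $A_j(y)$. On $D_{\rm cris}(\rho_k)$ we have
$$p^{-\sum_j(h_{j,1}+\dots+h_{j,i})}\operatorname{tr}(\wedge^i\varphi^f)\equiv m_i(y_k)\pmod p.$$
Since $m_i(1)=1$, we have $|m_i(y_k)|\to1$. Thus the Newton polygons tend to the Hodge polygon, whose slopes differ by at least $1$.

Order the eigenvalues by increasing valuation. Then $|\alpha_i(\rho_k)|\to1$, and $U_i(\rho_k)\equiv m_i(y_k)\pmod{p^{1/2}}$ for large $k$. For $i\ne j$, the reduction of $m_im_{j-1}/(m_{i-1}m_j)$ takes different values at $1$ and $-1$. Hence $\alpha_i(\rho_k)/\alpha_j(\rho_k)$ is Gaussian. ∎

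**Lemma 2.3.** *Let $a:G_{\mathbb Q_p}\to GL_2(\overline{\mathbb Z}_p)$ be induced from a crystalline character of $G_{\mathbb Q_{p^2}}$ with Hodge–Tate weights $0$ and $p-1$. If $\rho$ is a.o. and $h_{\tau,n}-h_{\tau,1}\le p-2$ for all $\tau$, then $\rho\otimes a|_{G_K}$ is strictly a.o.*

*Proof.* Berger–Li–Zhu [BLZ] (take their $k=p$) construct a family over $\mathbb Z_p[[x]]$ of crystalline representations with weights $\{0,p-1\}$ and Frobenius polynomial $X^2-xX+p^{p-1}$. Up to an unramified twist, $a$ is its fibre at $0$.

So there are refined $a_k\sim a|_{G_K}$ whose normalized eigenvalues $\beta_k,\beta_k'$ have $|\beta_k|=|\beta'_k|^{-1}$ equal to any prescribed element of $p^{\mathbb Q}$ slightly below $1$. Take $\rho_k$ as in Definition 2.1 and arrange that
$$|\beta_k|\to1,\qquad|\beta_k|^2<\min_{i,j}|\alpha_i(\rho_k)/\alpha_j(\rho_k)|.$$

The weights of $\rho_k\otimes a_k$, in increasing order, are the $h_{\tau,i}$ followed by the $h_{\tau,i}+p-1$. Refine it so that its normalized eigenvalues are
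$$\alpha_1\beta_k,\dots,\alpha_n\beta_k,\ \alpha_1\beta_k',\dots,\alpha_n\beta_k'.$$
Ratios within either half are Gaussian by hypothesis. Ratios between the halves have absolute values different from $1$ and tending to $1$, so they are Gaussian too. The proper partial products have absolute values $|U_i||\beta_k|^i$ for $0<i\le n$ and $|U_i||\beta_k|^{n-i}$ for $0<i<n$. All are less than $1$. ∎

## 3. Branches

Assume now that $\zeta_p\in K$, so that $\bar\epsilon=1$. Call $h$ *neutral* if the characters (2.2) are residually unramified. Every weight becomes neutral over a finite extension, and then stays so.

Let $R^h_{\bar\rho}$ be Kisin's semistable lifting ring of weight $h$ [K1]. It is reduced, $\mathcal O$-flat and equidimensional of dimension $1+n^2+[K:\mathbb Q_p]n(n-1)/2$. Its crystalline quotient is a union of components and has regular generic fibre. A crystalline lift $\rho$ therefore lies on a unique crystalline component $\mathcal C(\rho)$.

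Let $\mathcal X=\mathcal X_K$ be the stack of rank $n$ étale $(\varphi,\Gamma)$-modules. We use the following from [EG, Theorems 1.2.1 and 4.8.12, Proposition 4.8.10].

* The reduced substack $\mathcal X_{\rm red}$ is algebraic and of finite type over $\mathbb F$.
* There is a closed $p$-adic formal substack $\mathcal X^h\subset\mathcal X$, flat and of finite type over $\mathcal O$, whose versal rings are the $R^h_{\bar\rho}$.

**Lemma 3.1.** *For every smooth chart $\operatorname{Spf}A\to\mathcal X^h$, there is a unique monic $P_A\in A[1/p][X]$ specializing to the characteristic polynomial of $\varphi^f$ at all closed points.*

*Proof.* The ring $A$ is reduced because the versal rings are. This gives uniqueness.

Twist so that the weights lie in $[0,c]$. Restriction to a Kummer tower gives an étale $\varphi$-module with $A$-coefficients [EG, §3.7]. Its Breuil–Kisin lattices $\mathfrak M$ of height at most $c$ are parametrized by a proper $\mathcal L\to\operatorname{Spf}A$ [EG, §3.1].

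Over each completed local ring of $A$, this is the projective morphism of [K1, §1]. After inverting $p$ it is a closed immersion [K1, Proposition 1.6.4]. It is also surjective, since all points are semistable, and so it is an isomorphism. The theorem on formal functions gives $\Gamma(\mathcal L,\mathcal O)[1/p]=A[1/p]$. Take the characteristic polynomial of $\varphi^f$ on $\mathfrak M/u\mathfrak M$. ∎

Form the splitting algebra of $P_A$, which is free of rank $n!$ over $A[1/p]$. Let $\tilde A$ be its $A$-subalgebra generated by the elements $U_i$ of (2.1). These have supremum norm at most $1$, so they are integral over $A$. Thus $\tilde A$ is finite over $A$, and $\tilde A[1/p]$ is the whole splitting algebra.

This construction commutes with flat base change. It defines a closed substack $\tilde{\mathcal X}^h\subset\mathcal X^h\times\mathbb A^n$, finite over $\mathcal X^h$, and finite $R^h_{\bar\rho}$-algebras $\tilde R^h_{\bar\rho}$. The $\overline{\mathbb Z}_p$-points of $\tilde R^h_{\bar\rho}$ are the refined lifts. Each of its components surjects onto a component of $R^h_{\bar\rho}$.

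Put
$$\Delta=\prod_iU_i\prod_{i<j}(U_iU_{j-1}-U_jU_{i-1}).$$
Let $\mathcal Z^h$ be the open substack $\Delta\ne0$ of the special fibre of $\tilde{\mathcal X}^h$.

**Proposition 3.2.** *Let $h$ be neutral. Then $\mathcal Z^h$ is smooth over $\mathbb A^n_{\mathbb F}$. Its $\overline{\mathbb F}_p$-points are the pairs $(\bar\rho,U)$ such that $\Delta(U)\ne0$ and $\bar\rho$ is conjugate to an upper triangular representation with diagonal $(\operatorname{ur}(U_i/U_{i-1}))_i$. Consequently $\mathcal Z=\mathcal Z^h\subset\mathcal X_{\rm red}\times\mathbb A^n$ is independent of $h$.*

*Proof.* Take a pair $(\bar\rho,U)$ with $\Delta(U)\neq0$, which we may assume is defined over $\mathbb F$. The elements $\bar\alpha_i=U_i/U_{i-1}$ are distinct. Let $B$ be the localization of $\tilde R^h_{\bar\rho}$ at $U$, possibly zero. It is $\mathcal O$-flat.

At each $\overline{\mathbb Z}_p$-point of $B$ all $U_i$ are units, so the $\varphi_i$ are distinct. Thus $B[1/p]$ is étale over $R^h_{\bar\rho}[1/p]$, and $B$ is reduced. These points are triangular with diagonal (2.2). So if $B\ne0$, then $\bar\rho$ has the stated form.

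Conversely, suppose $\bar\rho$ has that form. Let $\mathfrak n\subset\mathfrak b\subset\operatorname{ad}\bar\rho$ be the subalgebras attached to its flag. Since the $\bar\alpha_i$ are distinct and $\bar\epsilon=1$,
$$H^0(G_K,\operatorname{ad}\bar\rho/\mathfrak b)=0,\qquad H^2(G_K,\mathfrak n)=0.$$
Let $B'$ represent lifts with an invariant flag lifting the given one, whose graded pieces agree with (2.2) on inertia. The first vanishing makes $B'$ a quotient of the universal lifting ring. The second makes it formally smooth over the deformation ring of $(\bar\alpha_i)_i$.

Every $\overline{\mathbb Z}_p$-point of $B'$ is crystalline. Indeed, for $i<j$ the character $\chi_i\chi_j^{-1}$ has negative Hodge–Tate weights and is not $\epsilon$. The dimension formulas therefore give $H^1_f=H^1$ for each successive extension.

So $B$ and $B'$ are reduced flat quotients of one ring with the same $\overline{\mathbb Z}_p$-points, and $B=B'$. This proves the first two assertions. The last follows because a reduced closed substack of $\mathcal X_{\rm red}\times\{\Delta\ne0\}$ is determined by its $\overline{\mathbb F}_p$-points. ∎

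Now take $\bar\rho=\mathbf 1$, the trivial $n$-dimensional representation, and drop it from the notation. Let $R^{\rm alg}$ be the quotient of its universal lifting ring cut out by $\mathcal X_{\rm red}$. The versal morphism algebraizes to a regular morphism $\operatorname{Spec}R^{\rm alg}\to\mathcal X_{\rm red}$. For every neutral $h$,
$$Z_K:=\operatorname{Spec}R^{\rm alg}\times_{\mathcal X_{\rm red}}\mathcal Z=\operatorname{Spec}(\tilde R^h/\varpi)[1/\Delta].$$
This scheme is regular, and it is flat over $\mathbb A^n_{\mathbb F}$. A *branch* is a connected component of $Z_K$.

Since $\tilde R^h$ is $\mathcal O$-flat, it is regular along $Z_K$. Hence **each branch lies on exactly one irreducible component of $\operatorname{Spec}\tilde R^h$, and meets no other.** Let $\rho$ be a crystalline lift of $\mathbf 1$ of weight $h$. We call $b$ a *branch of $\rho$* if the component through $b$ lies over $\mathcal C(\rho)$.

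We also need a second description of branches. Let $\mathcal N_K$ be the normalization of the closure of $\mathcal Z$ in $\mathcal X_{\rm red}\times\mathbb A^n$. It is finite over $\mathcal X_{\rm red}$. Its pullback to $R^{\rm alg}$ is normal and finite over a complete local ring. It is therefore a disjoint union of irreducible local schemes, and $Z_K$ is dense and open in it.

Thus branches correspond bijectively to points of the finite fibre $\mathcal N_{K,\mathbf 1}$ over $\mathbf 1$. Call a branch *strict* if $U_1,\dots,U_{n-1}$ vanish at the corresponding point.

**Lemma 3.3.** *Let $\rho$ be a crystalline lift of $\mathbf 1$ of neutral weight.*

1. *If $\rho$ is strictly a.o., it has a strict branch.*
2. *For finite $K'/K$, restriction induces a map $b\mapsto b_{K'}$ on branches, independent of the weight. If $b$ is a branch of $\rho$, then $b_{K'}$ is a branch of $\rho|_{G_{K'}}$.*

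*Proof.* (1) Infinitely many of the refined $\rho_k$ lie on one component $\operatorname{Spec}B$ of $\operatorname{Spec}\tilde R^h$ over $\mathcal C(\rho)$. Since $|\Delta(\rho_k)|\to1$, no power of $\Delta$ lies in $\varpi B$. So this component meets $Z_K$, and hence contains a branch. The ring $B$ is local, and $U_i$ is a nonunit in it for $0<i<n$. So the branch is strict.

(2) Restriction gives a map $\operatorname{Spec}\tilde R^h_K\to\operatorname{Spec}\tilde R^h_{K'}$. It pulls $U_i$ back to $c_iU_i^m$, where $m$ is the residue degree and $c_i\equiv1$ by neutrality. On $Z_K$ it is thus independent of $h$.

By flatness, the $\alpha_i$ are algebraically independent at the generic point of $b$. That point therefore maps into $Z_{K'}$, which defines $b_{K'}$. The component through $b$ maps into the union of the components over $\mathcal C(\rho|_{G_{K'}})$. One of these meets $b_{K'}$, as required. ∎

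## 4. Strict branches eventually coincide

**Theorem 4.1.** *Let $n\geq 2$. Suppose that $\zeta_p\in K$ and that $K(\zeta_{p^\infty})/K$ is totally ramified. Put $K_s=K(\zeta_{p^s})$. If $b,b'$ are strict branches, then $b_{K_s}=b'_{K_s}$ for large $s$.*

*Proof.* We work over $k=\overline{\mathbb F}_p$. Put $\Gamma_s=\operatorname{Gal}(K(\zeta_{p^\infty})/K_s)$. All the $K_s$ have the same field of norms $\mathbb F_q((T))$.

Let $A$ be a $k$-algebra. Decompose according to the embeddings of $\mathbb F_q$, and put $\sigma=\varphi^f$. Then $\mathcal X_{K_s}(A)$ is the groupoid of rank $n$ projective étale $\sigma$-modules over $A((T))$ with a commuting continuous semilinear action of $\Gamma_s$. Here $\sigma$ is $A$-linear and $\sigma(T)=T^q$. The character $\operatorname{ur}(\alpha)$ corresponds to a $\Gamma_s$-fixed basis vector $e$ with $\sigma e=\alpha e$.

Restriction maps $\mathcal Z_K$ to $\mathcal Z_{K_s}$, hence $\mathcal N_K$ to $\mathcal N_{K_s}$. On fibres over $\mathbf 1$ it induces $b\mapsto b_{K_s}$. We must show that $b$ and $b'$ agree in
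$$\mathcal B=\varinjlim_s\mathcal N_{K_s,\mathbf 1}(k).$$

**Step 1: forgetting $\Gamma$.** *Every free étale $\sigma$-module over $A((T))$ admits an action of some $\Gamma_s$. Any two such actions agree on an open subgroup.*

Let $\Phi$ be the matrix of $\sigma$. Suppose $\Phi^{\pm1}$ have poles of order at most $c$, and fix $N>2c/(q-1)$. The matrix $G_\gamma$ of $\gamma$ must satisfy
$$G_\gamma=\Phi\,\sigma(G_\gamma)\,\gamma(\Phi)^{-1}.$$
For $\gamma$ near $1$ we have $\Phi\gamma(\Phi)^{-1}\equiv1\pmod{T^N}$. The right side is then a contraction of $1+T^NM_n(A[[T]])$, so there is a unique solution in that set.

Uniqueness gives the cocycle relation. The same argument with larger $N$ gives continuity. Any continuous action has $G_\gamma\equiv1\pmod{T^N}$ for $\gamma$ near $1$, so it agrees with this one there.

**Step 2: a normal family.** Fix integers $\kappa_1<\dots<\kappa_n$. Put $\mu_i=(q-1)\kappa_i$ and $d_i=\mu_1+\dots+\mu_i$.

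Let $\mathcal S$ be the reduced affine $k$-scheme of matrices $\Phi$ of Laurent series such that all $i\times i$ minors are divisible by $T^{d_i}$ and $T^{-d_n}\det\Phi$ is a unit power series. It is the preimage in the loop group of a Schubert variety in the affine Grassmannian $\operatorname{Gr}$. Hence it is integral and normal [Fa], and its $k$-points are dense. Define
$$U_i(\Phi)=\big(T^{-d_i}\operatorname{tr}\wedge^i\Phi\big)\big|_{T=0}.$$
Both $\mathcal S$ and the $U_i$ are invariant under $\Phi\mapsto g^{-1}\Phi\sigma(g)$ for $g\in GL_n(A[[T]])$. By Step 1, for large $s$ we get a morphism $\mathcal S\to\mathcal X_{K_s}\times\mathbb A^n$.

We claim that $\mathcal S[1/\Delta]$ maps into $\mathcal Z_{K_s}$. It suffices to check this on $k$-points $\Phi$. The matrix $\Psi=T^{-\mu_1}\Phi$ is integral, and $\Psi(0)$ has rank one and trace $U_1\neq0$. Let $x_0$ be an eigenvector of $\Psi(0)$ with eigenvalue $U_1$. Then $(U_1^{-1}\Psi\sigma)^mx_0$ converges to a primitive vector $x$ with $\Psi\sigma(x)=U_1x$. In an integral basis beginning with $x$,
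$$\Phi=\begin{pmatrix}U_1T^{\mu_1}&*\\0&\Phi'\end{pmatrix}.$$
Here $\Phi'$ satisfies the conditions on minors for $(\mu_2,\dots,\mu_n)$, and $U_{i-1}(\Phi')=U_i/U_1$.

By induction, and since $q-1$ divides each $\mu_i$, the $\sigma$-module has a flag with graded pieces $\operatorname{ur}(U_i/U_{i-1})$. These are pairwise nonisomorphic, so the flag is unique and hence $\Gamma_s$-stable. The pro-$p$ group $\Gamma_s$ acts trivially on the $\sigma$-eigenline of each graded piece. Proposition 3.2 now gives the claim.

By normality, the morphism lifts uniquely to $j:\mathcal S\to\mathcal N_{K_s}$.

**Step 3: a connected Kisin variety.** Define a closed subset of $\operatorname{Gr}$ by
$$X=\{\,g:\ g^{-1}\sigma(g)\in\mathcal S,\quad U_i(g^{-1}\sigma(g))=0\ \text{ for }0<i<n\,\}.$$
*Any two points of $X$ are joined by a finite chain of irreducible subvarieties of $X$.*

The constant group $GL_n$ acts on $X$ by left multiplication. The closure of an orbit of the diagonal torus contains a fixed point $T^\nu$, with $\nu\in\mathbb Z^n$. Permutations of $\nu$ lie in one $GL_n$-orbit. For increasing $\nu$, the point $T^\nu$ lies in $X$ exactly when
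$$\sum\nu_i=\sum\kappa_i,\qquad \nu_1+\dots+\nu_i>\kappa_1+\dots+\kappa_i\quad(0<i<n).$$
Indeed, the weak inequalities express membership in $\mathcal S$. Equality at $i$ would force $\nu_i\le\kappa_i<\kappa_{i+1}\le\nu_{i+1}$, and hence $U_i=1$.

Suppose $T^\nu\in X$ and $\nu_a-\nu_c\ge2$. Put $g_x=T^\nu(1+xT^{-1}E_{ac})$ for $x\in k$. Then
$$g_x^{-1}\sigma(g_x)=(1+yE_{ac})\,T^{(q-1)\nu},\qquad y=x\big(T^{(q-1)(\nu_a-\nu_c)-q}-T^{-1}\big)\in T^{-1}k[[T]].$$
For $0<i<n$, the $i\times i$ minors have valuation at least $d_i+(q-1)-1>d_i$. So $g_x\in X$.

As $x\to\infty$, the lattice $g_x$ tends to $T^{\nu-e_a+e_c}$. This move decreases $\sum\nu_i^2$. After finitely many moves, the entries of $\nu$ differ by at most one. Such a $\nu$ is unique up to permutation, which proves the assertion.

Let $g\in GL_n(k((T)))$ lie over $X$. It trivializes the $\sigma$-module with matrix $g^{-1}\sigma(g)$, and by Step 1 it does so $\Gamma_s$-equivariantly for large $s$. So $j$ assigns to $g$ an element $\beta(g)\in\mathcal B$.

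Now let $g\in GL_n(\mathcal O(Y)((T)))$ be a family of such matrices over an irreducible affine variety $Y$. Step 1 over $\mathcal O(Y)$ gives a morphism from $Y$ to some finite scheme $\mathcal N_{K_s,\mathbf 1}$. So $\beta$ is constant on $Y$.

The loop group is a Zariski locally trivial torsor over $\operatorname{Gr}$, and any two elements of $GL_n(k[[T]])$ are joined within that group by an open subset of a line. Therefore **$\beta$ is constant.**

**Step 4: every strict branch is a value of $\beta$.** Let $b$ be a strict branch. Put $A=k[[t]]$ and $L=k((t))$. Choose a local morphism from $\operatorname{Spec}A$ to the component of $\mathcal N_K\times_{\mathcal X_{\rm red}}\operatorname{Spec}R^{\rm alg}$ attached to $b$, with generic point in $Z_K$.

We obtain a $(\sigma,\Gamma)$-module $D$ over $A((T))$, a trivialization of $D/tD$, and elements $U_i\in A$, with $U_i\in tA$ for $0<i<n$. The module $D$ is free, since $A((T))$ is a principal ideal domain.

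We first show that $D_L$ has a flag with graded pieces $\operatorname{ur}(\alpha_i)$, where $\alpha_i=U_i/U_{i-1}$. The point $\operatorname{Spec}L\to\mathcal Z$ descends to a finitely generated $\mathbb F$-subalgebra $B\subset L$. The Herr complex of $D_B\otimes\operatorname{ur}(\alpha_1)^{-1}$ is perfect and commutes with base change [EG, §5.1]. Every closed fibre has nonzero $H^0$, by Proposition 3.2.

So $D_B$ contains a nonzero $\Gamma$-fixed vector $e_1$ with $\sigma e_1=\alpha_1e_1$. Some linear functional is nonzero on $e_1$. After inverting the leading coefficient of its value, $e_1$ spans a direct summand. Induction on the quotient gives the flag.

Thus $\sigma$ has an upper triangular matrix $(c_{ij})$, with $c_{ii}=\alpha_i$, in some basis $(e_i)$ of $D_L$. In the basis $(T^{\kappa_i}e_i)$ its matrix is
$$(T^{\kappa_j-\kappa_i}c_{ij})_{i,j}\cdot T^\mu.$$
If all gaps $\kappa_{i+1}-\kappa_i$ are large, this matrix lies in $\mathcal S(L)$, and its invariants are the given $U_i$.

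Since $\operatorname{Gr}$ is ind-proper, the lattice spanned by this basis extends over $A$. So $D$ has a basis in which $\sigma$ has matrix $\Phi\in\mathcal S(A)$, with $U_i(\Phi)=U_i$. By Step 1 and the uniqueness of lifts to the normalization, $j\circ\Phi$ agrees with our original morphism to $\mathcal N_{K_s}$ for large $s$.

The trivialization of $D/tD$ gives $\Phi\bmod t=g^{-1}\sigma(g)$. Strictness says that $g$ lies over $X$, and we have $b=\beta(g)$ in $\mathcal B$.

One choice of $\kappa$ works for both $b$ and $b'$. Step 3 finishes the proof. ∎

Combining this with Lemma 3.3 gives the following.

**Corollary 4.2.** *Let $K/\mathbb Q_p$ be any finite extension. Let $\rho,\rho'$ be potentially strictly a.o. representations of $G_K$ of the same dimension $n\ge 2$, with arbitrary weights. There is a finite extension $K'/K(\zeta_p)$ such that, over every finite extension of $K'$, both are crystalline lifts of $\mathbf 1$ of neutral weight, and they have a branch in common.*

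## 5. Automorphy lifting with change of weight

**Theorem 5.1.** *Let $F$ be an imaginary CM field, $n\geq2$ and $p>2n+1$. Let $\rho:G_F\to GL_n(\overline{\mathbb Z}_p)$ be continuous and unramified almost everywhere, with $\bar\rho$ satisfying (G). Let $\rho'=r_\iota(\pi)$ be an automorphic lift of $\bar\rho$. Suppose that for every $v\mid p$:*

* *$\rho|_{G_{F_v}}$ and $\rho'|_{G_{F_v}}$ are potentially strictly a.o.;*
* *the Langlands parameter of $\pi_v$ has zero monodromy operator.*

*Then $\rho$ is automorphic.*

No relation is assumed between the weights $h$ of $\rho$ and $h'$ of $\rho'$.

*Proof.* **Step 1: base change.** Make a solvable CM base change preserving (G), as in the proof of [ACC+, Theorem 6.1.1], but also with large completions at $p$. We may then assume that $\rho$ and $\pi$ are unramified outside a finite set $S=S_p\sqcup S_1\sqcup S_2$, and that the following hold.

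* Every prime lying below $S$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$.
* The maximal totally real subfield $F^+$ contains a field of degree at least $5$ in which $p$ splits completely.
* At the places $v\in S_p$ above $p$, $\pi_v$ is unramified and the conclusion of Corollary 4.2 holds. Let $b_v$ be a common branch.
* For $v\in S_1$, we have $q_v\equiv1\pmod p$, $\bar\rho|_{G_{F_v}}$ is trivial, $\rho$ is unipotently ramified, and $\pi_v$ has Iwahori-fixed vectors.
* $S_2$ consists of two auxiliary degree one places, of distinct odd residue characteristics, with $H^2(G_{F_v},\operatorname{ad}\bar\rho)=0$.

Condition (G3) supplies $S_2$ and shows that $\zeta_p\notin F$. The group $\bar\rho(G_{F(\zeta_p)})$ is adequate, by (G1) and the appendix to [Th].

Take the level $\mathcal K$ to be Iwahori at $S_p\cup S_1$, pro-$v$ Iwahori at $S_2$, and hyperspecial elsewhere. It is neat. Let $X_{\mathcal K}$ be the locally symmetric space and $\mathfrak m$ the maximal ideal attached to $\bar\rho$.

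For each $v\in S_1$, choose $n$ distinct characters of $k_v^\times$ of order dividing $p$, and call this collection $\chi$. For $w\in\{h,h'\}$ and $\psi\in\{1,\chi\}$, let $V_{w,\psi}$ be the coefficient system $\mathcal V_\lambda(\psi^{-1})$ of [ACC+, §6.5], where $w_{\tau,i}=\lambda_{\tau,n+1-i}+i-1$. Its reduction $\bar V_w$ does not depend on $\psi$.

For $v\mid p$ we have the integrally normalized Hecke operators $U_{v,i}$ of [ACC+, §§2.2.5, 5.2]. We multiply $U_{v,i}$ by the unit $\epsilon(\operatorname{Art}\varpi_v)^{-i(i-1)/2}\equiv1$. Its eigenvalues are then given by (2.1), for orderings of the Frobenius eigenvalues of the Tate-normalized Langlands parameter.

**Step 2: patching.** We use the Taylor–Wiles construction of [ACC+, §§6.4–6.5], extended to adequate image in [MT], with no local conditions at $S$. For an integer $m$, the common rank of the groups of diamond operators, it uses the rings
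$$S_\infty=\mathcal O[[\mathbb Z_p^m]][[y_1,\dots,y_{n^2|S|-1}]],\qquad R_\infty=\Big(\widehat\bigotimes_{v\in S}R_v^\square\Big)[[x_1,\dots,x_g]],$$
where $g=m-n^2[F^+:\mathbb Q]$.

The Taylor–Wiles primes depend only on $\bar\rho$ and $S$. At level $N$, the complex $C_N(V)$ is dual to a summand of the cohomology complex of $V$ cut out by Hecke operators away from $p$. It is therefore exact in $V$ and carries the Hecke operators at $p$.

We patch the systems $V_{w,\psi}$, $\bar V_w$ and the trivial system $\mathbb F$ along one ultrafilter. This gives perfect $S_\infty$-complexes $C_\infty(V)$, with cohomology
$$H(V)=\varprojlim_{\mathfrak b\subset S_\infty\text{ open}}\ \operatorname*{ulim}_N\ H^*\big(C_N(V)\otimes^{\mathbf L}S_\infty/\mathfrak b\big).$$
For fixed $\mathfrak b$, the groups on the right have bounded finite order. So operators, exact sequences and identities present for every $N$ pass to the limit.

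The Hecke operators away from $p$ give a finite commutative $S_\infty$-algebra $T_\infty$ acting on all the $H(V)$, and a surjection $R_\infty\to T_\infty^{\rm red}$. We regard supports as subsets of $\operatorname{Spec}R_\infty$ or, when we include the $U_{v,i}$, of $\operatorname{Spec}R_\infty[U]$.

Let $\mathfrak a\subset S_\infty$ be the augmentation ideal. Then $C_\infty(V)\otimes^{\mathbf L}S_\infty/\mathfrak a$ is dual to $R\Gamma(X_{\mathcal K},V)_{\mathfrak m}$. The lifts $\rho,\rho'$ define points $x_\rho,x_{\rho'}$ of $\operatorname{Spec}R_\infty$. Such a point lies in the support of $H(V_{w,1})$ exactly when its eigensystem occurs in $H^*(X_{\mathcal K},V_{w,1})_{\mathfrak m}[1/p]$, and it then lies over $\mathfrak a$.

This rational cohomology is cuspidal. It is concentrated in $l_0+1$ consecutive degrees, where $l_0=n[F^+:\mathbb Q]-1$ [ACC+, §2.4].

**Step 3: supports.** For $v\in S_1$, let $R_v^\psi$ be Taylor's ring of lifts on which inertia has the characteristic polynomial prescribed by $\psi$. Put
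$$P^\psi=\Big(\widehat\bigotimes_{v\in S_1}R_v^\psi\ \widehat\otimes\ \widehat\bigotimes_{v\in S_2}R_v^\square\Big)[[x_1,\dots,x_g]].$$
By [Ta, Proposition 3.1] and [BLGHT, Lemma 3.3]:

* both rings are equidimensional, with generic points of characteristic zero;
* $P^1/\varpi=P^\chi/\varpi$;
* $\operatorname{Spec}P^\chi$ is irreducible;
* each generic point of $\operatorname{Spec}P^1/\varpi$ lies on exactly one component of $\operatorname{Spec}P^1$.

Let $X_{w,\psi}=\operatorname{Spec}\big(\widehat\bigotimes_{v\mid p}R_v^w\,\widehat\otimes\,P^\psi\big)$. Define $\tilde X_{w,\psi}$ in the same way using the $\tilde R^w_v$. The components of these schemes, and of their special fibres, are products of components of the factors [BLGHT, Lemma 3.3]. Both schemes have dimension
$$1+n^2|S|+\tfrac12n(n-1)[F:\mathbb Q]+g=\dim S_\infty-l_0.$$

*We claim that the support of $H(V_{w,\psi})$ in $\operatorname{Spec}R_\infty[U]$ is finite over a closed subset of $X_{w,\psi}$, and that its characteristic zero points lie in $\tilde X_{w,\psi}$.*

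Finiteness holds because $H(V_{w,\psi})$ is finite over $T_\infty$. The condition at $S_1$ follows from [ACC+, Theorem 3.1.1].

At $p$ we use the main theorem of [He]. Its hypotheses on $F$ and $\mathfrak m$ hold by Step 1 and (G). Take a neat level that is maximal at $p$, and coefficients $\mathcal V_\lambda\otimes\Sigma$. Here $\Sigma$ is a tensor product of lattices in irreducible constituents of the representations $\operatorname{Ind}_{\mathrm{Iw}_v}^{GL_n(\mathcal O_{F_v})}1$. The theorem gives two assertions, modulo an ideal of the Hecke algebra whose nilpotence degree is bounded independently of the level:

* the map from $R_v^\square$ to the Hecke algebra factors through $R_v^w$;
* if an element $z$ of the Bernstein centre acts integrally, and its image $\eta(z)\in R_v^w[1/p]$ under local Langlands lies in $R^w_v$, then $z$ acts as $\eta(z)$.

The lattice $\operatorname{Ind}_{\mathrm{Iw}_v}^{GL_n(\mathcal O_{F_v})}\mathcal O$ has a fixed finite filtration whose graded pieces are such lattices. By Shapiro's lemma, the same assertions hold at Iwahori level, once $z$ is scaled by a fixed power of $p$. Hochschild–Serre handles the twist by $\psi$. An endomorphism of $C_N(V)$ that vanishes on cohomology is nilpotent of bounded order. So the assertions pass to the patched limit.

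The Iwahori–Hecke algebras at $p$ therefore act on $H(V_{w,\psi})[1/p]$, with their centres acting through $\eta$ up to nilpotents. By the Bernstein presentation, the $U_{v,i}$ define a refinement at every characteristic zero point of the support. This proves the claim.

**Step 4: independence of the weight.** Projection to the lowest weight line gives a surjection $\bar V_w\to\mathbb F$. It is equivariant for the Iwahori subgroups at $p$ and for the rescaled action of the dominant elements $\operatorname{diag}(\varpi_v^{a_1},\dots,\varpi_v^{a_n})$. The action on the target is trivial, because $w$ is neutral and $\zeta_p\in F_v$.

A strictly dominant element acts as zero on the kernel. Hence $\prod_{v,i}U_{v,i}$ kills the cohomology complex of the kernel at every level. We obtain an isomorphism of graded $T_\infty[U]$-modules
$$H(\bar V_w)[U^{-1}]\cong H(\mathbb F)[U^{-1}]. \tag{5.1}$$

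For $x\in\operatorname{Spec}R_\infty[U]$, put $e_x(V)=\sum_i(-1)^i\operatorname{length}H^i(V)_x$ when these lengths over $T_\infty[U]_x$ are finite. Put $e_x(V)=0$ outside the support.

Let $\theta$ be a generic point of $\operatorname{Spec}P^1/\varpi$. Together with the branches $b_v$, it determines a point $z(\theta)\in\operatorname{Spec}R_\infty[U]$. This single point is a generic point of the special fibre of each of the four schemes $\tilde X_{w,\psi}$. In each of them it has exactly one proper generization $\xi_{w,\psi}(\theta)$, by §3 and the properties of $P^\psi$.

By Step 3, the support of $H(V_{w,\psi})$ localized at $z(\theta)$ consists of at most these two points. Indeed, dimension rules out a proper generization in characteristic $p$.

For a finite module $M$ over a local ring with such support,
$$\operatorname{length}(M/\varpi M)-\operatorname{length}M[\varpi]=c\cdot\operatorname{length}M_\xi,$$
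where $\xi$ is the generic point and $c>0$ does not depend on $M$. To see this, note that both sides are additive, and check it on quotients by prime ideals.

Apply this to the long exact sequence for multiplication by $\varpi$ on $V_{w,\psi}$. All $U_{v,i}$ are units at $z(\theta)$, so (5.1) gives, for all $w$ and $\psi$,
$$e_{z(\theta)}(\mathbb F)\ne0\iff e_{\xi_{w,\psi}(\theta)}(V_{w,\psi})\ne0. \tag{5.2}$$
Since $\operatorname{Spec}P^\chi$ is irreducible, $\xi_{w,\chi}(\theta)$ is independent of $\theta$. So if the conditions (5.2) hold for one $\theta$, they hold for all $\theta$.

**Step 5: nonvanishing.** The complex $C_\infty(V_{h',1})_{\mathfrak a}$ is nonzero, because of $\pi$. It has a free model in $l_0+1$ consecutive degrees. By Step 3, its cohomology has codimension at least $l_0$. By [CG, Lemma 6.2], that cohomology lies in one degree and is Cohen–Macaulay of codimension $l_0$.

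Hence some component of $X_{h',1}$ through $x_{\rho'}$ has a generic point $\xi_0$ at which $H(V_{h',1})$ is nonzero in exactly one degree.

For $v\mid p$, the representation $\pi_v$ is generic and unramified. By [He, Theorem 1.1], no two Frobenius eigenvalues of $\rho'|_{G_{F_v}}$ have ratio $q_v$. This is an open condition, and it forces a semistable representation to be crystalline. So $\xi_0$ lies over $\mathcal C(\rho'|_{G_{F_v}})$, and no ratio equals $q_v$ at $\xi_0$.

The geometric fibre of $H(V_{h',1})$ at $\xi_0$ is a nonzero finite-dimensional module for the Iwahori–Hecke algebras at $p$. The unramified principal series with its central character is irreducible. So every simple subquotient is the space of Iwahori invariants of that principal series, and in it every refinement occurs.

Thus $e_\xi(V_{h',1})\neq0$ for every generic point $\xi$ of $\tilde X_{h',1}$ over $\xi_0$. Each $b_v$ is a branch of $\rho'|_{G_{F_v}}$, so one of these points has the form $\xi_{h',1}(\theta)$. The conditions (5.2) therefore hold for all $\theta$.

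Now take $(w,\psi)=(h,1)$. Each $b_v$ is a branch of $\rho|_{G_{F_v}}$, and every component of $\operatorname{Spec}P^1$ contains some $\theta$. So the support of $H(V_{h,1})$ contains the product of the $\mathcal C(\rho|_{G_{F_v}})$ with all of $\operatorname{Spec}P^1$. In particular it contains $x_\rho$. By Step 2 and solvable descent, $\rho$ is automorphic. ∎

## 6. Proof of Theorem A

We need a variant of Qian's residual theorem, with good reduction at $p$.

**Proposition 6.1.** *Let $\bar r_1,\dots,\bar r_k$ be continuous irreducible representations of $G_F$ over $\overline{\mathbb F}_p$, of dimensions $2\le n_i<p$. There is an imaginary CM field $E$, Galois over $\mathbb Q$ and linearly disjoint from $F^{\rm av}$, such that each $\bar r_i|_{G_{FE}}$ has an automorphic lift $s_i=r_\iota(\pi_i)$ with the following properties at every $v\mid p$:*

* *for each $\tau$, the $\tau$-Hodge–Tate weights of $s_i$ are consecutive integers;*
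* *$s_i$ is potentially a.o.;*
* *the parameter of $\pi_{i,v}$ has zero monodromy operator.*

*Proof.* Adjoining a suitable imaginary quadratic field, we may assume that $F$ is imaginary. We recall what is proved in [Q, §4], where our $p$ is called $l$.

Given $\bar r$, Qian chooses an integer $N$ prime to $p$, an auxiliary prime $l'$, and a CM field $E_1=LF^{\rm suff}(\zeta_N)$ Galois over $\mathbb Q$. He constructs a geometrically connected curve $T_W$ over $FE_1$. It is finite étale over the base $\mathbb A^1\setminus\mu_N$ of the Dwork family.

Let $L'/\mathbb Q$ be totally real, Galois, and linearly disjoint from a certain fixed number field. Suppose a point of $T_W(FE_1L')$ has image $t$ of positive valuation at every place above $l'$. He shows that:

* the Dwork representation $V_{\lambda,t}$, with $\lambda\mid p$, is automorphic;
* a finite order twist of it lifts $\bar r$;
* $E=E_1L'$ is linearly disjoint from $F^{\rm av}$.

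Such a point comes from Moret-Bailly's theorem [Q, Proposition 4.2], applied to the restriction of scalars of $T_W$ to $\mathbb Q$. Qian's condition on $t$ at $p$ is used only to prove ordinarity. We make two changes.

First, we treat all the $\bar r_i$ together. The conditions on $N$ and $l'$ can be met simultaneously, by [Q, Lemma 2.3] and the proof of [Q, Proposition 4.1] with $\mathcal M=\{n_i-1\}_i$. Successive applications of [Q, Lemma 2.1] give a common $L$. We then use the product of the curves $T_{W_i}$, which is geometrically connected.

Second, we change the condition at $p$. The field $L$ may be enlarged, provided it stays totally real, Galois and linearly disjoint from a fixed field. By [CHT, Lemma 4.1.2], we may therefore assume that every $T_{W_i}$ has a point above $t=0$ over every $p$-adic completion $K$ of $FE_1$. In Moret-Bailly's theorem, we require $p$ to split completely in $L'$ and the global point to be close to these local points.

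Then $t\in K$ is as small as we wish, with $K$ fixed. By [Q, Lemma 3.10(1),(2)], $V_{\lambda,t}$ and $V_{\lambda,0}$ are crystalline with the same consecutive weights. By Krasner's lemma, they are congruent as representations of $G_K$ modulo any prescribed power of $p$. Sufficiently close $\mathcal O$-points of a lifting ring share a component, so $V_{\lambda,t}\sim V_{\lambda,0}|_{G_K}$.

The representation $V_{\lambda,0}$ is crystalline over the unramified field $\mathbb Q_p(\zeta_N)$. It is a.o. by Lemma 2.2(2), and hence so is $V_{\lambda,t}$.

Finally, the fibre at $t$ has good reduction at $v\mid p$, so its $l'$-adic cohomology is unramified and pure there. By semisimplified local–global compatibility [Va], all Frobenius eigenvalues of the parameter of $\pi_{i,v}$ have the same absolute value. Its monodromy operator is therefore zero. ∎

*Proof of Theorem A.* The case $n=1$ is class field theory. Enlarge $F^{\rm av}$ so that it is Galois over $\mathbb Q$ and contains $\zeta_p$ and the fields cut out by the given residual representations. Apply Proposition 6.1 and put $F'=FE$. Condition (G) persists over $F'$.

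Fix one of the given $r$, and let $s$ be the corresponding automorphic lift. By Lemma 2.2, $r$ is potentially a.o. at $p$. We show that $r|_{G_{F'}}$ is automorphic.

We first construct an auxiliary induced representation. Put $L=F^{\rm av}E$, and make the following choices in order.

* An imaginary quadratic field $M$ in which $p$ is inert, ramified at a prime $l_0$ that is unramified in $L$.
* An algebraic character $\psi_0$ of $G_M$, crystalline at $p$ with weights $0$ and $p-1$.
* A multiple $m$ of the order of $\bar\psi_0$, prime to $p$. We take $m>\#\mathbb F$, where $\mathbb F$ contains all eigenvalues of $\bar r$.
* A prime $l_1\equiv1\pmod m$ that splits in $M$ and is unramified for $L$ and $\psi_0$.
* A character $\psi_1$ of order $m$, totally ramified at one place above $l_1$, and unramified at the other and at $p$. It exists by the Grunwald–Wang theorem.

Put $\psi=\psi_0\psi_1$ and $a=\operatorname{Ind}_{G_M}^{G_{\mathbb Q}}\psi$. The projective image of $\bar a$ is dihedral of order $2m$, and it is generated by inertia at $l_0$ and $l_1$. So the field it cuts out is linearly disjoint from $L$.

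It follows that $(\bar r\otimes\bar a)|_{G_{F'}}$ satisfies (G).

* For (G1), the projective image of $G_{F'(\zeta_p)}$ is the product of the two projective images.
* For (G2), pair a Frobenius element witnessing (G2) for $\bar r$ with a rotation of order $m$, and apply Chebotarev's theorem. The new eigenvalue ratios $\zeta_m^{\pm1}x_i/x_j$ lie outside $\mathbb F$.
* For (G3), pair an element witnessing (G3) for $\bar r$ with the identity.

By quadratic base change and automorphic induction [AC], the irreducible representation
$$s\otimes a=\operatorname{Ind}_{G_{F'M}}^{G_{F'}}(s\otimes\psi)$$
is automorphic. Its weights are regular because $n<p$, and its parameters at $p$ have zero monodromy. By Lemma 2.3, both $s\otimes a$ and $r\otimes a$ are potentially strictly a.o. at $p$. Theorem 5.1, in dimension $2n$, gives $(r\otimes a)|_{G_{F'}}\cong r_\iota(\Pi)$.

By strong multiplicity one, $\Pi$ is invariant under twisting by the quadratic character of $F'M/F'$. By [AC], its base change is $\Pi_1\boxplus\Pi_2$, with each $\Pi_j|\det|^{-n/2}$ regular algebraic and cuspidal on $GL_n$. Comparing Galois representations shows that the irreducible representation $r|_{G_{F'M}}\otimes\psi$ is attached to one of these. Untwisting and descending, $r|_{G_{F'}}$ is automorphic. ∎

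## 7. Compatible systems

Recall that the members $r_\lambda$ of a weakly compatible system are semisimple, with common Frobenius polynomials outside a finite set $S$. They are de Rham with common Hodge–Tate weights, and crystalline at the $p$-adic places outside $S$.

**Lemma 7.1.** *There is a prime $l$, split completely in $F$ and not below $S$, with the following property. For every $\lambda\nmid l$, every irreducible constituent $r$ of $r_\lambda$, and every $v\mid l$, the number $l$ is not an eigenvalue of $\operatorname{ad}r(\operatorname{Frob}_v)$.*

*Proof.* Apply Serre's theorem on component groups (see [BLGGT, Lemma 5.3.1]) to the system $(\operatorname{Ind}_F^{\mathbb Q}r_\lambda)\oplus\epsilon$. It gives a finite Galois $L/\mathbb Q$, containing $F$, such that the Zariski closure $G_\lambda$ of the image of $G_L$ is connected reductive for all $\lambda$.

Among primes not below $S$ that split completely in $L$, choose $l$ minimizing the total multiplicity of $l$ as an eigenvalue of the $\operatorname{ad}r_\lambda(\operatorname{Frob}_v)$, $v\mid l$. This number does not depend on $\lambda$.

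Fix $\lambda$ and write $r_\lambda=\bigoplus r_i$. The number just minimized is $\sum_{\tau,i,j}m_{\tau ij}(\operatorname{Frob}_l)$. Here $\tau$ runs over embeddings of $F$, and $m_{\tau ij}(g)$ is the multiplicity of the eigenvalue $1$ of $g\in G_\lambda$ on $(r_i\otimes r_j^\vee)^\tau\otimes\epsilon$.

Each $m_{\tau ij}$ is upper semicontinuous, $G_\lambda$ is irreducible, and Frobenius elements are dense. So each $m_{\tau ij}$ takes its minimum at $\operatorname{Frob}_l$. It remains to show that the minimum of $m_{\tau ii}$ is zero.

If not, then on the connected centre of $G_\lambda$ the character $\epsilon$ is the ratio of the central characters of two irreducible constituents $\rho,\rho'$ of $r_i^\tau|_{G_L}$. By Clifford theory they are conjugate, say of dimension $d$. Then $\det\rho=\epsilon^d\det\rho'$ on the connected centre, and hence on $G_\lambda$. This is impossible, because conjugate de Rham characters are pure of the same weight. ∎

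*Proof of Theorem B.* By [BLGGT, Proposition 5.3.2], for $\lambda$ above a density one set of primes $p$, the reduction of every irreducible constituent of $r_\lambda$ satisfies (G1).

Take $l$ as in Lemma 7.1. Consider the algebraic numbers $x-lx'$, where $x,x'$ are Frobenius eigenvalues at a common place above $l$, possibly equal. For large $p$, all the nonzero ones are $p$-adic units. Then (G2) and (G3) hold for every constituent.

For large $p$ the constituents are also Fontaine–Laffaille, and $p>4n+1$. Theorem A gives the required extension $F'=FE$.

By Brauer's theorem, write $1=\sum_jm_j\operatorname{Ind}_{F_j}^F\chi_j$, with $F'/F_j$ solvable and $\chi_j$ a character of $\operatorname{Gal}(F'/F_j)$. Each constituent $r_i$ is automorphic over each $F_j$, by descent. Up to finitely many Euler factors,
$$L^S(\mathcal R,s)=\prod_{i,j}L^S(r_i|_{G_{F_j}}\otimes\chi_j,s)^{m_j}.$$
The right side is meromorphic on $\mathbb C$. ∎

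*Proof of Theorem C.* By [AHTW, Theorem 1.2.1 and Corollary 1.2.2], $r_\iota(\pi)$ is de Rham with the expected weights, and crystalline wherever $\pi$ is unramified. So these representations form a regular weakly compatible system.

Take $p$ as in Theorem B, write $r_\iota(\pi)=\bigoplus_{i=1}^kr_i$, and keep the notation $F_j,\chi_j,m_j$. By regularity the $r_i$ are pairwise nonisomorphic. We follow the Rankin–Selberg argument of [BLGGT, §5.5].

Every automorphic Galois representation has an integer weight $w$, by Clozel's purity lemma. Its Frobenius eigenvalues, divided by $q_v^{w/2}$, are the Satake parameters of a unitary cuspidal representation. By Jacquet–Shalika, their absolute values lie strictly between $q_v^{-1/2}$ and $q_v^{1/2}$.

Let $w$ be the weight of $r_\iota(\pi)$, and $w_i$ that of $r_i|_{G_{F'}}$. Applying the bound for $\pi$ to the eigenvalues in $\det r_i$ gives $|w_i-w|<1$. So $w_i=w$.

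For large $S$, every factor on the right of
$$L^S(\pi\times\pi^\vee,s)=\prod_{i,i',j}L^S\big((r_i\otimes r_{i'}^\vee)|_{G_{F_j}}\otimes\chi_j,\ s\big)^{m_j}$$
is therefore the Rankin–Selberg $L$-function of two unitary cuspidal representations. By Jacquet–Shalika and Shahidi, such a factor has a simple pole at $s=1$ if $r_i\otimes\chi_j\cong r_{i'}$ on $G_{F_j}$. Otherwise it is holomorphic and nonzero there.

The left side has a simple pole at $s=1$. By Frobenius reciprocity,
$$1=\sum_jm_j\dim\operatorname{Hom}_{G_{F_j}}\big(r_\iota(\pi)\otimes\chi_j,\ r_\iota(\pi)\big)=\dim\operatorname{End}_{G_F}r_\iota(\pi)=k.\qquad∎$$
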